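\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Cau}{\mathcal{C}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Mean dimension of Brody maps]{Mean dimension of Brody maps: higher dimensional sources and homogeneous targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The one-Lipschitz holomorphic maps from $\C^n$ to a compact Hermitian manifold $X$ form a dynamical system.
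We compute its mean dimension when $X$ is a projective space and $n$ is arbitrary, and when $n=1$ and $X$ is any compact homogeneous complex manifold.
In both cases it is twice the maximal density of the Chern character $\ch_n(X)$, for every Hermitian metric.
This extends Tsukamoto's formula for Brody curves in the projective space.
We also show that the formula fails for general targets, and that for every $n\geq 2$ it fails for some homogeneous target.
\end{abstract}

\section{Mean dimension formula}

Let $X$ be a compact connected complex manifold with a Hermitian metric.
For a holomorphic map $f:\C^n\to X$, let $|df|$ be the operator norm of its derivative.
We call $f$ a \textbf{Brody map} if $|df|\leq 1$ everywhere.
For $n=1$ these are the Brody curves, which detect the failure of Kobayashi hyperbolicity \cite{Brody}.
The space $\M(\C^n,X)$ of Brody maps is compact in the compact-open topology, and $\C^n$ acts on it by translation.

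This space is often infinite dimensional.
Gromov \cite{Gromov} introduced \textbf{mean dimension} to measure such systems.
Informally, $\dim(\M(\C^n,X):\C^n)$ is the number of real parameters of a Brody map per unit volume of the source.
The definition is recalled in Subsection \ref{sub: mean dimension}.

\begin{problem}[\textbf{Main problem}]
Express $\dim(\M(\C^n,X):\C^n)$ through the geometry of $X$.
\end{problem}

Let $Q_L:=[-L/2,L/2]^{2n}\subset\C^n$.
We define the \textbf{density} of a closed real $2n$-form $\alpha$ on $X$ by
\begin{equation}\label{eq: density}
\rho(\alpha):=\lim_{L\to\infty}\frac{1}{L^{2n}}\sup_{f\in\M(\C^n,X)}\int_{Q_L}f^*\alpha .
\end{equation}
The limit exists and depends only on the de Rham class of $\alpha$ (Subsection \ref{sub: density}).
Let $\ch_n(X)\in H^{2n}(X;\mathbb{R})$ be the degree $2n$ part of the Chern character of $TX$.
We call $X$ \textbf{homogeneous} if its biholomorphisms act transitively.

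\begin{theorem}[\textbf{Main theorem}]\label{thm: main}
Suppose that one of the following holds.

\noindent\textup{(A)} $X=\C P^N$, and $n,N\geq 1$ are arbitrary.

\noindent\textup{(B)} $n=1$, and $X$ is homogeneous.

\noindent Then, for every Hermitian metric on $X$,
\[ \dim(\M(\C^n,X):\C^n)=2\rho(\ch_n(X)). \]
The metric mean dimension for the distance $\sup_{z\in Q_1}d(f(z),g(z))$ has the same value.
\end{theorem}

Let $\omega$ be the Fubini--Study form, normalized so that a line has area one. Case (A) reads
\[ \dim(\M(\C^n,\C P^N):\C^n)=2(N+1)\,\rho(\omega^n/n!). \]
This number is zero if $N<n$.
It is positive if $N\geq n$, as one sees by rescaling a periodic map $\C^n\to(\C P^1)^n\to\C P^n$ built from elliptic functions and the symmetric product.
Case (B) reads
\[ \dim(\M(\C,X):\C)=2\rho(c_1(X)). \]
It covers all flag varieties, and $X$ need not be K\"ahler.
For example, the Grassmannian of $k$-planes in $\C^m$ gives $2m\rho(\omega)$, where $\omega$ is pulled back by the Pl\"ucker embedding.

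We review the earlier work.
Gromov \cite[Section 0.6 and Chapter 3]{Gromov} allowed sources of any dimension and obtained estimates without sharp constants.
For curves in $\C P^N$ with the Fubini--Study metric, Matsuo--Tsukamoto \cite{MT} proved the lower bound $2(N+1)\rho(\omega)$, and Tsukamoto \cite{T18} proved the matching upper bound.
(The number $\rho(\omega)$ is their energy density $\rho(\C P^N)$, by \cite[Theorem 1.3]{T12}.)
That formula lies in the intersection of (A) and (B).
Tsukamoto \cite{T24} later refined it to a Ruelle inequality for invariant measures, with the same source and target.
For curves in a projective variety $X$ with the induced metric, \cite{T08} gives the upper bound $4\rho(\omega)\dim_\C X$.
For the Grassmannian this is $4k(m-k)\rho(\omega)$.
Da Costa \cite{Costa} showed that Hopf surfaces give mean dimension zero.
For the homogeneous Hopf surfaces this also follows from (B), because their second Betti number vanishes.
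We know of no earlier computation of a nonzero value outside the case of curves in $\C P^N$.

One would like the formula to hold with no hypothesis at all. This is false.

\begin{proposition}\label{prop: examples}
\textup{(1)} The formula of Theorem \ref{thm: main} fails for $n=1$ and the Fermat quartic surface.

\noindent\textup{(2)} For every $n\geq2$ it fails for the smooth quadric of dimension $2n$, which is homogeneous, with a suitable Hermitian metric.
\end{proposition}

We do not have a corrected formula for arbitrary targets, and we do not determine the numerical values of the densities.

The proofs in \cite{MT,T18} make a curve nondegenerate by gluing rational curves where it moves slowly.
This gives $f^*TX$ uniform positivity.
The method meets an obstacle in each of our cases.
For $n\geq2$, the Hartogs phenomenon prevents us from inserting poles in a bounded region.
For a general flag variety, $f^*TX$ can have a trivial quotient even where $f$ moves fast.
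We therefore work without uniform positivity.
As in \cite{T18}, the upper bound passes through the metric mean dimension of Lindenstrauss--Weiss \cite{LW}.
We linearize at every scale, as in the proof of Ruelle's inequality, and then only have to count holomorphic sections.
For the lower bound we use invariant measures, as in \cite{T24}, and deform a map only where it behaves typically.
In case (A) the deformations are sums of products of two $L^2$ sections.
In case (B) they are given by maps into the automorphism group, and a Lie bracket argument removes the obstruction.

Several tools come from sampling theory.
The trace argument in Subsection \ref{sub: A upper} is Landau's \cite{Landau}, used in $\C^n$ by Lindholm \cite{Lindholm}, and the bound on the Bergman kernel follows Berman \cite{Berman}.
Interpolation by singular weights follows Berndtsson--Ortega-Cerd\`a \cite{BO}.
Improving decay by multiplying with peak sections is a standard device, used for instance in \cite{LO}.
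In case (B), the repeated use of corrections with cubic decay is taken from \cite{MT}, and the bracket argument is modelled on the Chow--Rashevskii theorem.

\section{Preliminaries}

\subsection{Mean dimension}\label{sub: mean dimension}

Let $\M_\lambda$ be the space of holomorphic maps $\C^n\to X$ with $|df|\leq\lambda$, and set $\M:=\M_1$.
For $\Omega\subset\C^n$ set $d_\Omega(f,g):=\sup_{z\in\Omega}d(f(z),g(z))$.
By the identity theorem, each $d_{Q_L}$ is a distance on $\M_\lambda$, and it induces the topology.

For a compact metric space $Y$, let $\widim_\varepsilon(Y)$ be the least dimension of a finite simplicial complex receiving a continuous map from $Y$ whose fibers have diameter less than $\varepsilon$.
Let $\#(Y,\varepsilon)$ be the least number of sets of diameter at most $\varepsilon$ that cover $Y$. We define
\begin{align*}
\dim(\M_\lambda:\C^n)&:=\lim_{\varepsilon\to0}\lim_{L\to\infty}L^{-2n}\,\widim_\varepsilon(\M_\lambda,d_{Q_L}),\\
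S(\varepsilon)&:=\lim_{L\to\infty}L^{-2n}\log\#(\M,d_{Q_L},\varepsilon).
\end{align*}
The limits in $L$ exist by subadditivity. Rescaling the source gives
\begin{equation}\label{eq: scaling}
\dim(\M_\lambda:\C^n)=\lambda^{2n}\dim(\M:\C^n).
\end{equation}
The \textbf{metric mean dimension} is the lower limit of $S(\varepsilon)/|\log\varepsilon|$ as $\varepsilon\to0$.
The theorem of Lindenstrauss--Weiss (\cite[Theorem 4.2]{LW}; see also \cite[Section 2.1]{T18}) states that
\begin{equation}\label{eq: LW}
\dim(\M:\C^n)\leq\liminf_{\varepsilon\to0}\frac{S(\varepsilon)}{|\log\varepsilon|}.
\end{equation}
We also need two standard facts. The first is in \cite[pp.~332--333]{Gromov}, and the second is a comparison of volumes.

\begin{lemma}\label{lem: ball}
Let $V$ be a real normed space of dimension $m$, and let $B_\delta(V)$ be its closed $\delta$-ball.

\noindent\textup{(1)} $\widim_\varepsilon(B_\delta(V))=m$ for $\varepsilon<\delta$.

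\noindent\textup{(2)} $B_1(V)$ contains at most $(1+2/\theta)^m$ points with mutual distances greater than $\theta$.
\end{lemma}

\subsection{Density}\label{sub: density}

Write $f^*\alpha=\alpha_f\,dV$. The function $f\mapsto\alpha_f(0)$ is continuous on $\M$.

\begin{lemma}\label{lem: density}
The limit \eqref{eq: density} exists. It equals the maximum of $\int\alpha_f(0)\,d\mu(f)$ over the invariant probability measures $\mu$ on $\M$, and this maximum is attained by an ergodic measure.
\end{lemma}

\begin{proof}
For invariant $\mu$, the integral equals the mean of $L^{-2n}\int_{Q_L}f^*\alpha$. So it is at most the lower limit in \eqref{eq: density}.
Conversely, take $f_L$ attaining the supremum, and average the point masses at $f_L(\cdot+z)$ over $z\in Q_L$.
A suitable weak limit is invariant and realizes the upper limit.
Finally, the maximum is attained at an extreme point of the set of invariant measures.
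\end{proof}

If $\alpha$ is exact, then $\int_{Q_L}f^*\alpha=O(L^{2n-1})$ by Stokes' theorem. Hence $\rho$ is defined on cohomology. Constant maps show that $\rho\geq0$.

\subsection{Notations}

$\bullet$ The constants in $x\lesssim y$ and $O(\cdot)$ depend only on $n$ and the Hermitian manifold $X$. Further dependence is shown by a subscript.

$\bullet$ In the lower bounds we fix several parameters and then let $L\to\infty$.
We write $x\lesssim_*y$ if the constant may depend on these parameters, but not on $L$ or on the map chosen for that $L$.

$\bullet$ $B(z,r)$ is the open ball, and $\norm{u}_\Omega:=\sup_\Omega|u|$.

$\bullet$ Let $f\in\M_2$, and let $g$ be holomorphic with $\delta:=d_{\C^n}(f,g)$ small.
Cauchy's estimate in local charts gives, for every smooth form $\alpha$,
\begin{equation}\label{eq: Cauchy}
|dg|\leq|df|+O(\delta),\qquad |g^*\alpha-f^*\alpha|\lesssim_\alpha\delta.
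\end{equation}

\section{Proof of the main theorem}

The theorem follows from two propositions. In both we assume (A) or (B).
They are proved in Section \ref{sec: A} for (A) and in Section \ref{sec: B} for (B).

\begin{proposition}\label{prop: upper}
For $c>\rho(\ch_n(X))$ and $0<\theta<1$ there is $\ell>0$ with the following property. Set $B:=B(0,4n\ell)$.
For every $f\in\M$, the space $H^\infty(B,f^*TX)$ of bounded holomorphic sections has a subspace $W$ of complex codimension at most $c\ell^{2n}$ such that
\[ \norm{u}_{Q_\ell}\leq\theta\norm{u}_B\qquad(u\in W). \]
\end{proposition}

\begin{proposition}\label{prop: lower}
For $0<c<\rho(\ch_n(X))$ and $1<\lambda<2$ there are $\delta,C,R>0$ with the following property.
For arbitrarily large $L$ there are a complex normed space $V$ of finite dimension at least $cL^{2n}$ and a continuous map $\Phi:B_\delta(V)\to\M_\lambda$ such that
\[ \norm{v-v'}\leq C\,d_{Q_{L+2R}}(\Phi(v),\Phi(v')). \]
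\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Proposition \ref{prop: lower} and Lemma \ref{lem: ball}(1) give
\[ \widim_\varepsilon(\M_\lambda,d_{Q_{L+2R}})\geq2cL^{2n}\qquad(\varepsilon<\delta/C). \]
By \eqref{eq: scaling}, $\lambda^{2n}\dim(\M:\C^n)\geq2c$. Letting $\lambda\to1$ and $c\to\rho(\ch_n(X))$ proves the lower bound.

For the upper bound take $c>\rho(\ch_n(X))$ and $\theta<1/8$. Take $\ell$ and $B$ from Proposition \ref{prop: upper}, and let $P$ be the integer part of $(1+2/\theta)^{2c\ell^{2n}}$.
We claim that there is $\delta_0>0$ such that, for $\delta\leq\delta_0$, no subset of $\M$ of $d_B$-diameter at most $\delta$ contains $P+1$ maps with mutual $d_{Q_\ell}$-distances greater than $4\theta\delta$.

Otherwise there are such maps $g_{k,0},\dots,g_{k,P}$ for a sequence $\delta_k\to0$. We may assume $g_{k,0}\to f$.
In local charts of $X$, the quotients $(g_{k,i}-g_{k,0})/\delta_k$ are uniformly bounded holomorphic functions.
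Along a subsequence they converge locally uniformly on $B$, and the limits transform as tangent vectors.
We obtain $u_0,\dots,u_P\in H^\infty(B,f^*TX)$ with $\norm{u_i}_B\leq1$ and $\norm{u_i-u_j}_{Q_\ell}\geq4\theta$ for $i\neq j$.
We may take $W$ closed.
By Lemma \ref{lem: ball}(2) in the quotient by $W$, some difference $u_i-u_j$ with $i\neq j$ is at distance at most $\theta$ from $W$.
Then $\norm{u_i-u_j}_{Q_\ell}\leq\theta+\theta(2+\theta)<4\theta$, a contradiction.

Thus a set of $d_B$-diameter at most $\delta$ splits into $P$ sets of $d_{Q_\ell}$-diameter at most $8\theta\delta$.
Apply this to the $k^{2n}$ translates of $Q_\ell$ that tile $Q_{k\ell}$:
\[ \#(\M,d_{Q_{k\ell}},8\theta\delta)\leq P^{k^{2n}}\,\#(\M,d_{Q_{(k+8n)\ell}},\delta). \]
Hence $S(8\theta\delta)\leq S(\delta)+2c\log(1+2/\theta)$ for all $\delta\leq\delta_0$.
Iterating, and using the monotonicity of $S$, we get
\[ \limsup_{\varepsilon\to0}\frac{S(\varepsilon)}{|\log\varepsilon|}\leq2c\,\frac{\log(1+2/\theta)}{\log(1/(8\theta))}. \]
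Let $\theta\to0$ and $c\to\rho(\ch_n(X))$. The theorem now follows from \eqref{eq: LW}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: examples}]
(1) The quartic has $c_1=0$. It contains a line, so its mean dimension is positive.

(2) The quadric $X\subset\C P^{2n+1}$ has $\ch_n(X)=(2n+2-2^n)[\omega]^n/n!$ and contains a linear subspace $Y\cong\C P^n$.
Let $\rho_Y>0$ be the density of $\omega^n/n!$ for Brody maps into $Y$.
Take a smooth $\chi\geq0$ on $X$ with zero set $Y$, and use the metric $(1+t\chi)\omega$.
For every $t\geq0$ the mean dimension is at least $2(n+1)\rho_Y$, by (A).
As $t\to\infty$, the spaces $\M(\C^n,X)$ decrease to the union of $\M(\C^n,Y)$ and the constant maps.
By Lemma \ref{lem: density} and weak compactness, $\rho(\ch_n(X))$ tends to $\max(2n+2-2^n,0)\rho_Y$.
This is less than $(n+1)\rho_Y$ when $n\geq2$.
\end{proof}

\section{Maps to the projective space}\label{sec: A}

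In this section $X=\C P^N$ and $\rho_0:=\rho(\omega^n/n!)$. Thus $\rho(\ch_n(X))=(N+1)\rho_0$.

\subsection{Potentials}

Write $f\in\M$ as $f=[F]$, with $F:\C^n\to\C^{N+1}\setminus\{0\}$ holomorphic.
Set $\varphi:=\log|F|^2$, and let $H=H_f$ be its complex Hessian. Then $0\leq H\lesssim I$ and
\[ f^*(\omega^n/n!)=\pi^{-n}\det H\,dV. \]
For a Hermitian matrix $A$ we write $A[w]:=\sum A_{jk}w_j\bar w_k$.

Since $f$ is Lipschitz, there is $r_0>0$, depending only on $X$, such that the holomorphic function $e_y(z):=\langle F(z),F(y)\rangle/|F(y)|$ satisfies $|F|/2\leq|e_y|\leq|F|$ on $B(y,2r_0)$.
On this ball the powers $e_y^t$ are defined, with $e_y^t(y)>0$.
The submean inequality for $\sigma/e_y^t$ gives, for holomorphic $\sigma$ and $0<t\leq1$,
\begin{equation}\label{eq: submean}
|\sigma(y)|^2e^{-t\varphi(y)}\lesssim\int_{B(y,r_0)}|\sigma|^2e^{-t\varphi}.
\end{equation}

Fix a smooth radial probability density supported in the unit ball.
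Let $\varphi_s$ be the convolution of $\varphi$ with its dilate to scale $s$, and let $H_s$ be the complex Hessian of $\varphi_s$. Then
\begin{equation}\label{eq: smoothing}
0\leq\varphi_s-\varphi\lesssim s^2,\qquad|\nabla(\varphi_s-\varphi)|\lesssim s,\qquad|\nabla H_s|\lesssim1/s.
\end{equation}
The first estimate holds because $0\leq\Delta\varphi\lesssim1$.
The second is the interior gradient estimate for the Laplacian on balls of radius $s$.
The third holds because $H_s$ is the convolution of the bounded function $H$.
The form $(i\partial\db\varphi_s)^n-(i\partial\db\varphi)^n$ is the exterior derivative of $i\db(\varphi_s-\varphi)\wedge\Theta$, where $\Theta$ is a closed form with $|\Theta|\lesssim1$. Hence
\begin{equation}\label{eq: Stokes}
\int_{Q_L}\det H_s=\int_{Q_L}\det H+O(sL^{2n-1}).
\end{equation}

We will use the following identity. If $G\neq0$ and $U$ are holomorphic with values in $\C^{N+1}$, and $U=aG+U^\perp$ with $U^\perp\perp G$, then
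\begin{equation}\label{eq: dbar a}
\frac{\partial a}{\partial\bar z_k}=\frac{\langle U^\perp,\partial G/\partial z_k\rangle}{|G|^2},\qquad\text{so}\qquad|\db a|\lesssim\frac{|U^\perp|}{|G|}\,\bigl|d[G]\bigr|.
\end{equation}

\subsection{Proof of Proposition \ref{prop: upper} in case (A)}\label{sub: A upper}

Fix a small $\eta>0$. Below, $\ell$ is large in terms of $\eta$ and $\theta$, independently of $f$.
Set $Q':=Q_{(1+\eta)\ell}$, $B':=B(0,2n\ell)$ and $s:=\ell^{1/2}$.
Take a smooth $b:\C^n\to[0,1]$ with $b=0$ on $Q_{1+\eta/2}$ and $b=1$ outside $Q_{1+\eta}$. Define
\[ \psi(z):=\varphi_s(z)+\ell^{3/2}b(z/\ell). \]
Let $\mathcal H$ be the Hilbert space of holomorphic functions on $B'$ with finite norm $\norm{\sigma}^2:=\int_{B'}|\sigma|^2e^{-\psi}$.

Let $y\in Q'$ and $A_y:=H_s(y)+\eta I$.
By \eqref{eq: smoothing}, the complex Hessian of $\psi$ is at most $A_y$ on $B(y,\ell^{1/4})$.
So $|\sigma|^2\exp(A_y[z-y]-\psi)$ is plurisubharmonic there.
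Averaging over circles centered at $y$ gives
\[ |\sigma(y)|^2e^{-\psi(y)}\int_{|w|<\ell^{1/4}}e^{-A_y[w]}\,dV\leq\norm{\sigma}^2. \]
As $\ell\to\infty$ the integral tends to $\pi^n/\det A_y$, uniformly because $\eta I\leq A_y\lesssim I$. Therefore
\[ \beta(y):=\sup_{\norm{\sigma}=1}|\sigma(y)|^2e^{-\psi(y)}\leq\pi^{-n}\det H_s(y)+O(\eta). \]
The quadratic form $\int_{Q'}|\sigma|^2e^{-\psi}$ on $\mathcal H$ has trace $\int_{Q'}\beta$.
By \eqref{eq: Stokes} and \eqref{eq: density}, this trace is at most $(\rho_0+O(\eta))\ell^{2n}$.
Let $W_0$ be the orthogonal complement of the eigenvectors with eigenvalue greater than $1-\eta$.
Its codimension is also at most $(\rho_0+O(\eta))\ell^{2n}$. For $\sigma\in W_0$,
\[ \norm{\sigma}^2\leq\eta^{-1}\int_{B'\setminus Q'}|\sigma|^2e^{-\psi}\lesssim\eta^{-1}\ell^{2n}e^{-\ell^{3/2}}\sup_{B'}\frac{|\sigma|^2}{|F|^2}. \]
Near $Q_\ell$ we have $\psi\leq\varphi+O(\ell)$. So \eqref{eq: submean} yields
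\begin{equation}\label{eq: gain}
\sup_{Q_\ell}|\sigma|/|F|\leq e^{-\ell}\sup_{B'}|\sigma|/|F|\qquad(\sigma\in W_0).
\end{equation}

The map $U\mapsto\frac{d}{dt}[F+tU]|_{t=0}$ identifies $f^*TX$ with $\C^{N+1}/\C F$.
For $u\in H^\infty(B,f^*TX)$, let $U^\perp$ be its representative orthogonal to $F$. Then $|U^\perp|/|F|$ is comparable to $|u|$.
Applying \eqref{eq: dbar a} to local holomorphic representatives, we find $\db U^\perp=vF$, where $v$ is a $\db$-closed $(0,1)$-form with $|v|\lesssim|u|$.
Let $w$ be the solution of $\db w=v$ of least norm in $L^2(B)$.
Then $\norm{w}_{B'}\lesssim\ell\norm{v}_B$.
Indeed, after rescaling $B$ to the unit ball, this follows from the $L^2$ estimate \cite[Theorem 4.4.2]{Hormander} and the Bochner--Martinelli formula.

Thus $U:=U^\perp-wF$ is a holomorphic representative of $u$, depends linearly on $u$, and satisfies $|U|/|F|\lesssim\ell\norm{u}_B$ on $B'$.
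Let $W$ consist of those $u$ for which all $N+1$ components of $U$ lie in $W_0$.
Its codimension is at most $(N+1)(\rho_0+O(\eta))\ell^{2n}$, and \eqref{eq: gain} gives $\norm{u}_{Q_\ell}\lesssim\ell e^{-\ell}\norm{u}_B$ on $W$.
Taking $\eta$ small and then $\ell$ large completes the proof. \qed

\subsection{Proof of Proposition \ref{prop: lower} in case (A)}

We use H\"ormander's theorem in the following form.

\begin{lemma}\label{lem: Hormander}
Let $\psi$ be plurisubharmonic on $\C^n$, and let $v$ be a smooth, compactly supported, $\db$-closed $(0,1)$-form.
Suppose the complex Hessian of $\psi$ is at least $\kappa I$ near the support of $v$, where $\kappa>0$.
Then $\db w=v$ has a solution with $\int|w|^2e^{-\psi}\leq2\kappa^{-1}\int|v|^2e^{-\psi}$.
\end{lemma}

This is \cite[Lemma 4.4.1]{Hormander}, applied to the smooth weights $\psi_\varepsilon+\varepsilon|z|^2\downarrow\psi$ and followed by a weak limit.

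\medskip
\noindent\textbf{Step 1: choice of a map.}
Let $\mu$ be an ergodic measure attaining $\rho_0$, and set $A:=\int H_f(0)\,d\mu$.
By the mean ergodic theorem, $H_s(0)\to A$ in $L^2(\mu)$ as $s\to\infty$.
Integrating \eqref{eq: Stokes} against $\mu$ and letting $L\to\infty$ shows that $\int\det H_s(0)\,d\mu=\pi^n\rho_0$ for every $s$.
Since $H_s$ is uniformly bounded, we conclude that
\[ \det A=\pi^n\rho_0>0. \]

Fix a small $\eta>0$.
By Vitali's covering theorem, a cube contains finitely many disjoint ellipsoids of the form $E_j=\{A[z-z_j]<r_j^2\}$ that fill a fraction at least $1-\eta$ of it.
Dilate the cube until $B(z_j,2r_0)\subset E_j$ and
\[ k_j:=(1-2\eta)r_j^2\geq(n+1)/\eta\qquad\text{for all }j. \]
Let $\ell$ be its side length.
For $L\in\ell\mathbb N$, tile $Q_L$ by copies of this configuration.

Call $E_j$ \textbf{good} for $f$ if $H_s\geq(1-\eta)A$ on $E_j$.
By the convergence above and the last estimate in \eqref{eq: smoothing}, we can fix $s$, independent of $L$, so that each ellipsoid is good with probability at least $1-\eta$.
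Hence some $f\in\M$ has good ellipsoids $E_j\subset Q_L$ $(j\in J)$ of total volume at least $(1-\eta)^2L^{2n}$. We fix this $f$.

\medskip
\noindent\textbf{Step 2: interpolation in $L^2$.}
Set $t_j(z):=A[z-z_j]/r_j^2$ and
\[ \psi:=\varphi_s+\sum_{j\in J}k_j(\log t_j+1-t_j)\,\mathbf 1_{E_j}. \]
Each summand is nonpositive and is $C^{1,1}$ away from $z_j$.
Its complex Hessian is at least $-(1-2\eta)A$ on $E_j$.
So $\psi$ is plurisubharmonic, with Hessian at least $\eta A$ on the good ellipsoids. Moreover $\psi-\varphi\lesssim_*1$ everywhere, and
\[ \bigl|\psi-\varphi-k_j\log|z-z_j|^2\bigr|\lesssim_*1\quad\text{on }B(z_j,r_0). \]

Let $t\in\{\eta,1-\eta\}$, and write $e_j:=e_{z_j}$.
Let $p=(p_j)_{j\in J}$ be polynomials in $z-z_j$ with $\deg p_j\leq tk_j-n$. We denote by $|p_j|$ the Euclidean norm of the coefficients.
Let $\chi_j$ be translates of a fixed cut-off, supported in $B(z_j,r_0)$ and equal to one on $B(z_j,r_0/2)$.
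Let $w$ be the solution of $\db w=\sum p_je_j^t\,\db\chi_j$ of least norm in $L^2(e^{-t\psi})$. Define
\[ T_t(p):=\sum_j\chi_jp_je_j^t-w. \]
This is an entire function depending linearly on $p$. By Lemma \ref{lem: Hormander},
\[ \int|T_t(p)|^2e^{-t\varphi}\lesssim_*\sum_j|p_j|^2. \]
Near $z_j$ the function $w$ is holomorphic and $|w|^2|z-z_j|^{-2tk_j}$ is integrable.
So its Taylor coefficients of degree at most $tk_j-n$ vanish.
Thus $T_t(p)/e_j^t$ agrees with $p_j$ at $z_j$ up to that degree.

Regard $p_j$ as the tuple whose other entries are zero.
By \eqref{eq: submean}, for each $z$ the functional $p\mapsto T_t(p)(z)e^{-t\varphi(z)/2}$ has norm $\lesssim_*1$.
Its squared norm is the sum of the squared norms of its restrictions to the entries. Therefore
\begin{equation}\label{eq: Bessel}
\sum_j|T_t(p_j)(z)|^2e^{-t\varphi(z)}\lesssim_*\max_j|p_j|^2.
\end{equation}

\noindent\textbf{Step 3: interpolation in $L^\infty$.}
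Let $1_j$ be the constant polynomial $1$ at $z_j$, and set $m_j:=\lfloor(1-\eta)k_j\rfloor-n$.
For polynomials with $\deg p_j\leq m_j$ and $p_j(z_j)=0$, define
\[ \sigma(p):=\sum_{j\in J}T_\eta(1_j)\,T_{1-\eta}(p_j). \]
By \eqref{eq: Bessel} and the Cauchy--Schwarz inequality, $|\sigma(p)|/|F|\lesssim_*\max|p_j|$ on all of $\C^n$.

At $z_j$, up to degree $m_j$, the function $\sigma(p)/e_j$ agrees with $p_j\cdot T_\eta(1_j)/e_j^\eta$.
The factor $T_\eta(1_j)/e_j^\eta$ equals one at $z_j$ and is $\lesssim_*1$ on $B(z_j,r_0)$.
Dividing power series and using Cauchy's estimate, we get $|p_j|\lesssim_*\sup_{B(z_j,r_0)}|\sigma(p)|/|F|$. In particular, $p\mapsto\sigma(p)$ is injective.

Let $V$ be the space of $\C^{N+1}$-valued functions whose components have the form $\sigma(p)$, with the norm $\norm{U}:=\sup_{\C^n}|U|/|F|$. We have shown that every $U\in V$ satisfies
\begin{equation}\label{eq: local control}
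U(z_j)=0\quad(j\in J),\qquad\norm{U}\lesssim_*\max_{j\in J}\sup_{B(z_j,r_0)}|U|/|F|.
\end{equation}
We have $m_j\geq(1-4\eta)r_j^2$, and the volume of $E_j$ is $\pi^nr_j^{2n}/(n!\det A)=r_j^{2n}/(n!\rho_0)$. Hence
\[ \dim V\geq(N+1)\sum_{j\in J}\frac{m_j^n}{n!}\geq(N+1)(1-4\eta)^n(1-\eta)^2\rho_0L^{2n}. \]
This is at least $cL^{2n}$ if $\eta$ was chosen small enough.

\medskip
\noindent\textbf{Step 4: the deformations.}
Set $\Phi(U):=[F+U]$ for $\norm{U}\leq\delta$. By \eqref{eq: Cauchy}, $\Phi(U)\in\M_\lambda$ if $\delta$ is small.
Take $U_1,U_2\in B_\delta(V)$ and $R\geq 2r_0+1$. Set
\[ G:=F+U_1,\qquad U:=U_2-U_1,\qquad d_0:=d_{Q_{L+2R}}(\Phi(U_1),\Phi(U_2)). \]
Write $U=aG+U^\perp$ with $U^\perp\perp G$. Then $|a|\lesssim\norm{U}$ and $a(z_j)=0$.
On $Q_{L+2R}$ we have $|U^\perp|/|G|=|G\wedge(G+U)|/|G|^2\lesssim d_0$. So $|\db a|\lesssim d_0$ there, by \eqref{eq: dbar a}.

On a complex disk of radius $R$ centered at $z_j$, the Cauchy transform writes $a$ as a holomorphic function plus an error $O(Rd_0)$.
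The Schwarz lemma then gives $|a|\lesssim\norm{U}/R+Rd_0$ on $B(z_j,r_0)$. By \eqref{eq: local control},
\[ \norm{U}\lesssim_*\norm{U}/R+Rd_0, \]
with a constant independent of $R$.
For a large $R$, independent of $L$, the first term on the right is absorbed. This proves the proposition. \qed

\section{Curves in homogeneous manifolds}\label{sec: B}

In this section $n=1$ and $X$ is homogeneous.
The automorphism group of $X$ is a complex Lie group acting holomorphically \cite{BM}. Let $\g$ be its Lie algebra.
The infinitesimal action $\xi\mapsto\xi\cdot x$ maps $\g$ onto $T_xX$, and we denote its kernel by $\g_x$.
Fix a Hermitian inner product on $\g$, and let $\Pi_x$ be the orthogonal projection onto $\g_x$.

Except in Lipschitz conditions, we measure tangent vectors by the quotient metric of $\g/\g_x$. It is uniformly equivalent to the given metric.
Let $\alpha$ be its first Chern form, and set $\rho:=\rho(\alpha)=\rho(c_1(X))$.

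\subsection{Proof of Proposition \ref{prop: upper} in case (B)}

Let $f\in\M_2$, and let $\h\subset\g$ be a subspace containing every $\g_{f(z)}$.
Then $E:=\h\cdot f$ is a holomorphic subbundle of $f^*TX$, of some rank $r$.
The quotient $f^*TX/E=\g/\h$ is trivial with a constant metric, so $E$ has first Chern form $f^*\alpha$.
For $\xi=(\xi_1,\dots,\xi_r)\in\h^r$, consider the section
\[ D:=(\xi_1\cdot f)\wedge\dots\wedge(\xi_r\cdot f) \]
of $\det E$. For a meromorphic $p:\C\to\C^r$ we write $\xi p:=\sum p_i\xi_i$.
We call $p$ \textbf{permitted} if $\xi p\cdot f$ is holomorphic.

\begin{lemma}\label{lem: determinant}
For every square $Q$ there is $\xi$ with $|\xi|\lesssim1$ and $\int_Q\bigl|\log|D|\bigr|\lesssim\mathrm{Area}(Q)$. For this $\xi$ the following hold, zeros being counted with multiplicity.

\noindent\textup{(1)} For every smooth compactly supported $\chi$,
\[ \Bigl|\sum_{D(z)=0}\chi(z)-\int\chi f^*\alpha\Bigr|\lesssim\int|\Delta\chi|\,\bigl|\log|D|\bigr|. \]

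\noindent\textup{(2)} Every holomorphic section $u$ of $E$ over an open set is $\xi p\cdot f$ for a unique meromorphic $p$, and $|p|\lesssim|u|/|D|$.

\noindent\textup{(3)} At each point, the principal parts of permitted functions form a space whose dimension is the order of vanishing of $D$.
\end{lemma}

\begin{proof}
Take the $\xi_i$ to be independent standard Gaussian vectors in $\h$.
Their images in $E_z$ are standard Gaussian vectors.
So the law of $|D(z)|$ depends only on $r$, and its logarithm is integrable. Fubini's theorem gives the required $\xi$.
Assertion (1) is the Poincar\'e--Lelong formula, and (2) is Cramer's rule.
In (3) the space is the cokernel of $\xi:\mathcal O^r\to\mathcal O(E)$ at the point. Its dimension is the order of $D$, by the Smith normal form.
\end{proof}

To prove the proposition, take $\h=\g$ and $Q=Q_{2\ell}$, and fix a small $\eta>0$. Let $Q'$ be the interior of $Q_{(1+\eta)\ell}$.
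Apply (1) to a cut-off that equals one on $Q'$, is supported in $Q_{(1+2\eta)\ell}$, and satisfies $|\Delta\chi|\lesssim_\eta\ell^{-2}$.
For large $\ell$ we find that $D$ has at most $(\rho+O(\eta))\ell^2$ zeros in $Q'$.

Let $W$ consist of the sections $u=\xi p\cdot f$ for which $p$ is holomorphic on $Q'$ and vanishes to order $m$ at the origin.
By (3), its codimension is at most $(\rho+O(\eta))\ell^2+rm$.
Let $u\in W$ with $\norm{u}_B\leq1$.
The function $\log|p|$ is subharmonic on $Q'$ and at most $O(1)-\log|D|$.
Averaging over disks of radius $\eta\ell/5$ gives $|p|\lesssim_\eta1$ on $Q_{(1+\eta/2)\ell}$.
By the Schwarz lemma, $|p|\lesssim_\eta q^m$ on $Q_\ell$, where $q=q(\eta)<1$.
So $\norm{u}_{Q_\ell}\leq\theta$ for some $m=m(\eta,\theta)$ independent of $\ell$. Taking $\ell$ large completes the proof. \qed

\subsection{Modifying a curve by automorphisms}

From now on $\rho>0$. Let $\mu$ be an ergodic measure attaining $\rho$.
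The Lie algebra generated by the $\g_{f(z)}$, $z\in\C$, is an invariant Borel function of $f$.
So it is almost surely a fixed subalgebra $\h$, and $\h\neq0$ because $\rho>0$.
The closed set $X':=\{x:\g_x\subset\h\}$ is invariant under $\exp\h$, and every curve in the support of $\mu$ takes values in $X'$.
All curves below take values in $X'$.

By Poincar\'e recurrence we can fix $f_0$ in the support of $\mu$ with two properties: the $\g_{f_0(z)}$ generate $\h$, and $f_0(\cdot+y)\to f_0$ along some sequence $y\to\infty$.

We write $\db=\partial/\partial\bar z$, and let $\Cau v(z):=\pi^{-1}\int v(w)(z-w)^{-1}\,dV(w)$ be the Cauchy transform, so that $\db\Cau v=v$.
A bounded measurable function $A:\C\to\h$ with compact support is \textbf{admissible} for a curve $g$ if $A(z)\in\g_{g(z)}$ for almost every $z$.
Set $J(\gamma):=(1-e^{-\mathrm{ad}\,\gamma})/\mathrm{ad}\,\gamma$.
Suppose $\gamma=\Cau v$ is uniformly small. The formula for the derivative of $\exp$ shows that
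\begin{equation}\label{eq: holomorphic}
\exp(\gamma)g\text{ is holomorphic if }J(\gamma)v\text{ is admissible for }g.
\end{equation}
Indeed, this map is continuous and locally in $W^{1,p}$ for all finite $p$, and it satisfies the Cauchy--Riemann equation almost everywhere.

Let $[A]:=\sup_z\int|A(w)|\,|z-w|^{-1}\,dV(w)$.
If $[A]$ is small, the contraction principle solves $v=J(\Cau v)^{-1}A$ among the $\h$-valued functions with $|v|\leq2|A|$.
Set $\Gamma_A:=\exp(\Cau v)$. If $A$ is admissible for $g$, then $\Gamma_Ag$ is holomorphic and lies within $O([A])$ of $g$.

By Ado's theorem we may regard $\h$ as a Lie algebra of matrices, and $\Gamma=\Gamma_A$ as a matrix function close to the identity.
Then $\db\Gamma=\Gamma A$ and $\Gamma(\infty)=1$, so $\Gamma=1+\Cau(\Gamma A)$.
The Neumann series shows that $\Gamma$ depends holomorphically on $A$. At infinity,
\[ \log\Gamma_A=a(A)z^{-1}+b(A)z^{-2}+O(z^{-3}), \]
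where the coefficients belong to $\h$ and are given by
\[ a(A)=\frac1\pi\int\Gamma A,\qquad b(A)=\frac1\pi\int z\Gamma A-\frac{a(A)^2}{2}. \]
We want both to vanish, since only then can the modification be repeated all over the plane.

\begin{lemma}\label{lem: decoupling}
Let $A_1,\dots,A_k$ be uniformly bounded and supported in a fixed disk, with $\sum[A_i]$ small.
Let $A:=\sum A_i(\cdot-y_i)$, where $|y_i-y_j|\geq R$ for $i\neq j$. As $R\to\infty$,
\begin{align*}
a(A)&=\sum_ia(A_i)+\sum_{i<j}\frac{[a(A_i),a(A_j)]}{y_j-y_i}+O(R^{-2}),\\
b(A)&=\sum_iy_i\bigl(a(A_i)+O(R^{-1})\bigr)+O(1).
\end{align*}
Here the constants may depend on $k$, $\h$, the disk and the bound.
\end{lemma}

\begin{proof}
Set $\Gamma:=\Gamma_A$ and $a_j:=\pi^{-1}\int\Gamma A_j(\cdot-y_j)$.
On the $j$th disk we have $\Gamma=h_j+\Cau(\Gamma A_j(\cdot-y_j))$, where
\[ h_j=1+\sum_{i\neq j}\frac{a_i}{y_j-y_i}+O(R^{-2}). \]
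The solution of this integral equation depends linearly and boundedly on $h_j$. For a constant matrix $h_j$ it is $h_j\Gamma_{A_j}(\cdot-y_j)$. Hence
\[ a_j=\Bigl(1+\sum_{i\neq j}\frac{a_i}{y_j-y_i}\Bigr)a(A_j)+O(R^{-2}). \]
In particular $a_j=a(A_j)+O(R^{-1})$.
Substitute this back, and use $a(A)=\sum a_j$ and $b(A)=\sum y_ja_j+O(1)$.
\end{proof}

\begin{lemma}\label{lem: span}
The vectors $a(A)$, for $A$ admissible for $f_0$ with $[A]$ small, span $\h$.
\end{lemma}

\begin{proof}
Let $\mathfrak v$ be their span.
Expanding $a(tA)$ in powers of $t$ shows that $\mathfrak v$ does not depend on the smallness threshold, and that it contains $\int A$.
So $\mathfrak v$ contains every $\g_{f_0(z)}$. It remains to show that $\mathfrak v$ is a subalgebra.

Let $A_1,A_2$ be admissible and small, and let $y\to\infty$ with $f_0(\cdot+y)\to f_0$.
Then $A_2^y(z):=\Pi_{f_0(z+y)}A_2(z)$ converges uniformly to $A_2$, and $A_2^y(\cdot-y)$ is admissible for $f_0$.
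Since $a$ is translation invariant,
\[ y\Bigl(a\bigl(A_1+A_2^y(\cdot-y)\bigr)-a(A_1)-a(A_2^y)\Bigr)\in\mathfrak v. \]
By Lemma \ref{lem: decoupling}, this converges to $[a(A_1),a(A_2)]$.
\end{proof}

\begin{definition}
A curve $g$ is \textbf{$\kappa$-nondegenerate} on a disk with center $y$ if, for all $\beta_0,\beta_1\in\h$, there is an admissible $v$ supported in the disk with
\[ \int v=\beta_0,\qquad\int(z-y)v=\beta_1,\qquad\norm{v}_{L^\infty}\leq\kappa^{-1}(|\beta_0|+|\beta_1|). \]
\end{definition}

This condition is stable.
If $g'$ is close enough to $g$ on the disk, in terms of $\kappa$ and the radius, then $g'$ is $\kappa/2$-nondegenerate.
To see this, replace $v$ by $\Pi_{g'}v$ and correct the small errors in the two integrals by iteration.

\begin{proposition}\label{prop: modification}
For every $\varepsilon>0$ there are a disk $\D$ centered at $0$ and $\delta_1,\kappa,C_1>0$ with the following property.
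For every holomorphic $g:\C\to X'$ with $d_\D(g,f_0)\leq2\delta_1$, there is a holomorphic $\hat g:\C\to X'$ that is $\kappa$-nondegenerate on $\D$ and satisfies
\[ d(g(z),\hat g(z))\leq\min(\varepsilon,C_1|z|^{-3})\qquad(z\in\C). \]
\end{proposition}

\begin{proof}
Set $q:=\dim\h$ and $k:=2q$.
By Lemma \ref{lem: span}, choose small $A^1,\dots,A^q$, admissible for $f_0$, such that the $a(A^m)$ form a basis of $\h$.
For $t\in\C^q$ set $A(t):=\sum t^mA^m$ and $a_0(t):=a(A(t))$.
Let $U\subset\C^q$ be a ball around $0$ so small that $2k[A(t)]$ is much smaller than $\varepsilon$ on $U$.
By the identity theorem, $\zeta\circ a_0$ is nonconstant on $U$ for every nonzero $\zeta\in\h^*$.

We claim that the map $\Sigma(t_1,\dots,t_k):=\sum a_0(t_i)$ from $U^k$ to $\h$ has a \textbf{regular zero}, that is, a zero at which its derivative is surjective.
Its zero set contains $0$, so it has dimension at least $kq-q$.
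Its critical set is the projection of the analytic set
\[ \{([\zeta],t)\in\mathbb P(\h^*)\times U^k:\ d(\zeta\circ a_0)(t_i)=0\text{ for all }i\}. \]
This set has dimension at most $(q-1)+k(q-1)=kq-q-1$, which proves the claim.
Consequently the map
\[ T_\infty:U^k\times U^k\to\h^2,\qquad T_\infty(t,t'):=(\Sigma(t)+\Sigma(t'),\Sigma(t')), \]
has a regular zero.
By Cauchy's estimate and the inverse function theorem, a regular zero persists, and moves little, under uniformly small holomorphic perturbations.

Using the recurrence of $f_0$, choose $y_1,\dots,y_k$ far apart, with each $f_0(\cdot+y_i)$ close to $f_0$ on the supports of the $A^m$.
Then choose a much larger $y$ such that the same holds for $y_{k+i}:=y+y_i$. For a curve $g$ and $t\in U^{2k}$, set
\[ A_{g,t}(z):=\Pi_{g(z)}\sum_{i=1}^{2k}A(t_i)(z-y_i),\qquad T_g(t):=\bigl(a(A_{g,t}),\,b(A_{g,t})/y\bigr). \]
By Lemma \ref{lem: decoupling}, these choices can make $T_{f_0}$ as close to $T_\infty$ as we like.
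Fix them so that $T_{f_0}$ has a regular zero $t^*$. Let $\D$ contain the supports of all $A_{g,t}$.

Set $\Gamma:=\Gamma_{A_{f_0,t^*}}$, and let a dot denote a derivative in $t$ at $t^*$.
Differentiating $\db\Gamma=\Gamma A$ gives
\[ \dot\Gamma\Gamma^{-1}=\Cau(\Gamma\dot A\Gamma^{-1}). \]
Here $\Gamma\dot A\Gamma^{-1}$ is supported in $\D$ and admissible for $\Gamma f_0$.
Since $a=b=0$ at $t^*$, the left side is $\dot az^{-1}+\dot bz^{-2}+O(z^{-3})$.
Thus $\int\Gamma\dot A\Gamma^{-1}=\pi\dot a$ and $\int z\Gamma\dot A\Gamma^{-1}=\pi\dot b$.
As $t^*$ is regular, $(\dot a,\dot b)$ takes all values in $\h^2$.
So $\Gamma f_0$ is $2\kappa$-nondegenerate on $\D$ for some $\kappa>0$.

If $\delta_1$ is small, then $T_g$ has a zero $t$ close to $t^*$. Set $\hat g:=\Gamma_{A_{g,t}}g$.
This curve is close to $\Gamma f_0$ on $\D$, so it is $\kappa$-nondegenerate there.
It is within $\varepsilon$ of $g$ by the choice of $U$.
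The cubic decay holds because $a(A_{g,t})=b(A_{g,t})=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop: lower} in case (B)}

Fix a small $\eta>0$, and a large $\ell=\ell(\eta)$ to be specified in Step 2.
For $L\in\ell\mathbb N$, divide the plane into squares of side $\ell$, called \textbf{cells}, so that $Q_L$ is a union of cells.

\medskip
\noindent\textbf{Step 1: choice of a curve.}
Apply Proposition \ref{prop: modification} with $\varepsilon$ much smaller than $\eta$ and $\lambda-1$.
Call $y$ a \textbf{return} of $f$ if $d_\D(f(\cdot+y),f_0)<\delta_1$.
Since $\mu$ is ergodic and $f_0$ lies in its support, almost every $f$ has a return.
So we can fix $R_1$ such that, with probability at least $1-\eta$, the center of a given cell is within $R_1$ of a return. Call such a cell \textbf{close}.
Taking expectations, we find $f$ in the support of $\mu$ for which the integral of $f^*\alpha$ over the close cells in $Q_L$ is at least $(\rho-O(\eta))L^2$.

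Fix a large $R_2$, independent of $L$.
Let $Y$ be a maximal $R_2$-separated set of returns in $Q_{L+2R_1}$.
Apply Proposition \ref{prop: modification} successively at the points of $Y$.
At any $z$, the modifications made at distance at least $R_2/2$ move the curve by $O(C_1R_2^{-3})$ in total, and there is at most one other modification.
So for large $R_2$ the hypothesis of the proposition holds at each stage.
The final curve $f'$ is $\kappa/2$-nondegenerate on $\D+y$ for all $y\in Y$, and $d_\C(f,f')\leq2\varepsilon$.
By \eqref{eq: Cauchy}, $|df'|\leq(1+\lambda)/2$, and the integral of $f'^*\alpha$ over the close cells in $Q_L$ is still at least $(\rho-O(\eta))L^2$.

Assign each cell whose center is within $R_1+R_2$ of $Y$ to a point of $Y$ nearest to its center.
Let $\Omega_y$ be the union of the cells assigned to $y$, and set $\Omega:=\bigcup\Omega_y$.
Then $\Omega$ contains the close cells in $Q_L$. If $R_2$ is large, $\Omega_y$ contains $\D+y$. Define
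\[ \mathcal V:=\Bigl\{v\in L^\infty(\Omega,\h):\ \int_{\Omega_y}v=\int_{\Omega_y}zv=0\text{ for all }y\in Y\Bigr\}. \]
For $v\in\mathcal V$, the contribution of $\Omega_y$ to $\Cau v(z)$ is $\lesssim_*(1+|z-y|)^{-3}\norm{v}_{L^\infty}$. Hence
\begin{equation}\label{eq: Cauchy bounded}
\norm{\Cau v}_\C\lesssim_*\norm{v}_{L^\infty}\qquad(v\in\mathcal V).
\end{equation}
By nondegeneracy, we can cancel the two integrals of any function over $\Omega_y$ by an admissible function on $\D+y$. This gives a linear operator
\begin{equation}\label{eq: P}
P:L^\infty(\Omega,\h)\to\mathcal V,\qquad\norm{P}\lesssim_*1,\qquad(Pw)\cdot f'=w\cdot f'.
\end{equation}

\noindent\textbf{Step 2: infinitesimal deformations.}
Apply Lemma \ref{lem: determinant} to $f'$, $\h$ and $Q_L$.
Call a cell $K\subset Q_L$ \textbf{good} if it is close and $\int_K\bigl|\log|D|\bigr|\leq\ell^2/\eta$.
The cells violating this inequality have total area $O(\eta L^2)$.
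By Lemma \ref{lem: determinant}(1), for a good cell $K$ the number of zeros of $D$ in the concentric square of side $(1-2\eta)\ell$ is at least
\[ \int_Kf'^*\alpha-O(\eta\ell^2)-O_\eta(1). \]
We choose $\ell$ so that the last error term and $2\dim X$ are both at most $\eta\ell^2$.

There is $\tau>0$, independent of $L$ and $f'$, such that every good cell $K$ contains concentric closed squares $K^-\subset K^+$, with sides between $(1-2\eta)\ell$ and $(1-\eta)\ell$, for which
\[ \mathrm{dist}(K^-,\partial K^+)\geq\tau,\qquad|D|\geq\tau\ \text{ on }K^+\setminus\mathrm{int}\,K^-. \]
Indeed, after translating $K$ to a fixed cell, the pairs $(f',\xi)$ lie in a compact set on which $\sup_K|D|\geq e^{-1/\eta}$.
For each pair in that set the zeros of $D$ are isolated, so such squares exist. They also work for nearby pairs.

Let $V_K$ be the space of permitted rational functions $p_K:\C\to\C^r$ with poles in $K^-$ and $p_K=O(z^{-3})$ at infinity.
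The decay imposes $2r$ linear conditions on the principal parts.
Let $V$ be the space of sums $p=\sum p_K$ over the good cells, with the norm $\norm{p}:=\max_K\sup_{\C\setminus K^+}|p_K|$.
By Lemma \ref{lem: determinant}(3),
\[ \dim V\geq(\rho-O(\eta))L^2\geq cL^2, \]
provided $\eta$ was chosen small enough. We claim that the holomorphic section $u_p:=\xi p\cdot f'$ satisfies
\begin{equation}\label{eq: norms}
\norm{u_p}_\C\lesssim_*\norm{p}\lesssim_*\norm{u_p}_{Q_L}.
\end{equation}
By the maximum principle at infinity, $|p_K(z)|\lesssim_*\norm{p}(1+\mathrm{dist}(z,K))^{-3}$ outside $K^+$.
So $|p|\lesssim_*\norm{p}$ outside the interiors of the $K^+$.
The curvature of $f'^*TX$ is bounded, so $\Delta\log|u_p|$ is bounded below by a constant depending only on $X$.
The maximum principle on each $K^+$ now gives the first inequality.
For the second, $|p|\lesssim|u_p|/\tau$ on $\partial K^-$, and outside $K^-$ the function $p_K$ is the Cauchy integral of $p$ over $\partial K^-$.

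Let $\chi$ be a sum of translates of a fixed cut-off, one supported in the interior of each good cell $K$ and equal to one near $K^+$.
Let $\tilde u_p(z)\in\h$ be the vector orthogonal to $\g_{f'(z)}$ with $\tilde u_p\cdot f'=u_p$. Set
\[ \gamma_p:=(1-\chi)\,\xi p+\chi\tilde u_p,\qquad v_p:=\db\gamma_p. \]
Then $\gamma_p\cdot f'=u_p$ is holomorphic, so $v_p\cdot f'=0$.
The function $\tilde u_p$ is the image of $u_p$ under a smooth bundle map $TX\to\g$, so $|\db\tilde u_p|\lesssim|u_p|$. Thus $\norm{v_p}_{L^\infty}\lesssim_*\norm{p}$.
The function $v_p$ is supported in the good cells.
By Stokes' theorem and the cubic decay of $p_K$, we have $\int_Kv_p=\int_Kzv_p=0$ for each of them.
Hence $v_p\in\mathcal V$. Since $\gamma_p$ vanishes at infinity, $\Cau v_p=\gamma_p$.

\medskip
\noindent\textbf{Step 3: the nonlinear equation.}
For small $v\in\mathcal V$ set $\mathcal N(v):=(J(\Cau v)-1)v$. By \eqref{eq: Cauchy bounded},
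\[ \norm{\mathcal N(v)-\mathcal N(v')}_{L^\infty}\lesssim_*(\norm{v}_{L^\infty}+\norm{v'}_{L^\infty})\norm{v-v'}_{L^\infty}. \]
Take $\delta$ small, independent of $L$. For $p\in B_\delta(V)$, the contraction principle solves
\[ v=v_p-P\mathcal N(v) \]
in $\mathcal V$. The solution $v(p)$ satisfies $v(0)=0$ and
\begin{equation}\label{eq: almost linear}
\norm{v(p)-v(p')-v_{p-p'}}_{L^\infty}\lesssim_*\delta\norm{p-p'}.
\end{equation}
By \eqref{eq: P}, this solution $v=v(p)$ satisfies
\[ (J(\Cau v)v)\cdot f'=(v+\mathcal N(v))\cdot f'=v_p\cdot f'=0. \]
So $\Phi(p):=\exp(\Cau v(p))f'$ is holomorphic, by \eqref{eq: holomorphic}.
It depends continuously on $p$, and it lies in $\M_\lambda$ for small $\delta$, by \eqref{eq: Cauchy}.

For small $\gamma,\gamma'\in\h$ and $x\in X$, Taylor's formula in a chart gives
\[ |(\gamma-\gamma')\cdot x|\lesssim d(\exp(\gamma)x,\exp(\gamma')x)+(|\gamma|+|\gamma'|)|\gamma-\gamma'|. \]
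Combining this with \eqref{eq: Cauchy bounded}, \eqref{eq: norms} and \eqref{eq: almost linear}, we obtain
\[ \norm{p-p'}\lesssim_*\norm{u_{p-p'}}_{Q_L}\lesssim_*d_{Q_L}(\Phi(p),\Phi(p'))+\delta\norm{p-p'}. \]
For small $\delta$ the last term is absorbed. This proves Proposition \ref{prop: lower}. \qed

\end{document}
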